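# Meridional rank, bridge number and the twisting of closed braids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be the closure of an $n$-braid with fractional Dehn twist coefficient $\omega$. We prove that, unless $L$ is the unknot, at least $\min\{n,|\omega|+1\}$ meridians are needed to generate the group of $L$. The bound is sharp. If $n\ge 3$ and $|\omega|>n-2$, it follows that the meridional rank, bridge number and braid index of $L$ all equal $n$. This answers a question of Feller and Hubbard. It also proves the meridional rank conjecture for these links, and hence for closures of random $n$-braids.

## 1. Introduction

The *meridional rank* $\operatorname{mr}(L)$ of a link $L\subset S^3$ is the least number of meridians that generate $G=\pi_1(S^3\setminus L)$. If $L$ is the closure of $\beta\in B_n$, then
$$\operatorname{mr}(L)\le \operatorname{bridge}(L)\le \operatorname{braid}(L)\le n .$$
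Write $\omega=\omega(\beta)\in\mathbb Q$ for the fractional Dehn twist coefficient of $\beta$ [Ma]. The full twist $\Delta^2$ satisfies $\omega(\Delta^2\beta)=\omega(\beta)+1$.

### Previous results

**Braid index.** Feller and Hubbard [FH1] proved that $|\omega|>n-1$ implies $\operatorname{braid}(L)=n$, which settled a conjecture of Malyutin and Netsvetaev [MN]. Their proof uses the Upsilon invariant and the generalized Jones conjecture. They asked whether $|\omega|>n-2$ suffices for $n\ge3$ ([FH1, Question 7.3], repeated in [FH2]), and confirmed this for $n=3$.

**Bridge number.** Himeno [Hi], extending work of Krishna and Morton [KM], proved that $\operatorname{bridge}(L)=n$ when $L$ is a knot and $\beta$ is a positive braid containing a full twist.

**Meridional rank.** The conjecture of Cappell and Shaneson that $\operatorname{mr}=\operatorname{bridge}$ is open [K3, Problem 1.18(a)]. The known cases include:

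- links of meridional rank two [BZim];
- Montesinos links [BZie] and torus links [RZ];
- knots whose exterior is a graph manifold [BDJW];
- families with suitable Coxeter quotients [BBK, BKP];
- iterated Whitehead doubles of two-bridge knots [GGLW].

I know of no earlier theorem giving $\operatorname{mr}(L)=n$, or $\operatorname{bridge}(L)=n$, for all sufficiently twisted $n$-braids with $n$ arbitrary.

### New results

**Theorem A.** *If the closure $L$ of $\beta\in B_n$ is not the unknot, then*
$$\operatorname{mr}(L)\ \ge\ \min\{\,n,\ |\omega(\beta)|+1\,\}.$$

**Corollary 1.** *If $n\ge3$ and $|\omega(\beta)|>n-2$, then $\operatorname{mr}(L)=\operatorname{bridge}(L)=\operatorname{braid}(L)=n$.*

Both statements are sharp. For $n\ge 3$ and $2\le m\le n$, consider the $n$-braid
$$(\sigma_1\cdots\sigma_{n-1}\sigma_{n-1}\cdots\sigma_1)^{m-1}\sigma_1\cdots\sigma_{n-1}.$$
It has $\omega=m-1$, and its closure is also the closure of an $m$-braid ([MN]; [FH1, Example 6.1]). So equality holds in Theorem A. The case $m=n-1$ shows that the threshold in Corollary 1 is optimal.

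**Corollary 2.** *Fix $n\ge3$ and a probability measure on $B_n$ whose support generates $B_n$ as a semigroup. After $\ell$ steps of the random walk, the closure has meridional rank, bridge number and braid index $n$ with probability $1-O(\ell^{-1/2})$.*

Theorem A comes from a lifting theorem. Let $F$ be the fundamental group of the $n$-punctured disc, with its natural surjection onto $G$. A *meridian of $F$* is a conjugate of a loop around one puncture.

**Theorem B.** *Let $n\ge3$ and let $k$ be an integer with $3\le k<|\omega|+1$. Any $k$ meridians of $G$ are the images of $k$ meridians of $F$ which either generate $F$ or generate a subgroup that injects into $G$. In particular, if $k<n$, any $k$ meridians of $G$ generate a free group.*

For torus links, freeness theorems of this kind go back to Rost and Zieschang [RZ]. For pseudo-Anosov braids we get more.

**Theorem C.** *Suppose that the Nielsen–Thurston piece of $\beta$ adjacent to the boundary of the disc is pseudo-Anosov, with $q$ prongs at that boundary. Then Theorems A and B hold with $q|\omega|$ in place of $|\omega|$.*

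### Method

The argument has a parallel in the book links of Aranda, Binns and Doig [ABD]. They drop transversality to the pages, count the resulting tangencies, and cancel tangencies by pushing arcs across the binding.

We work with a tree joining a set of meridians, instead of a link. Tangencies are measured against a monodromy-invariant family of rays leaving the axis. A path that crosses two consecutive rays has to turn around in the sector between them. These forced tangencies are the *gaps* of Section 2, and their number plays the role of the bridge index of a book link.

A relation among the meridians forces the tree to wind far around the axis (Section 3). If there are few meridians, branches of the tree can then be pushed across the axis so that the number of gaps drops (Section 5). No theorem of [ABD] is needed. Section 3 is modelled on the theory of rotating families [DGO], and Section 5 on Stallings folding [St].

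## 2. Rays, sectors and gaps

From now on $n\ge3$. Let $S$ be the plane minus $n$ points. Represent $\beta$ by a homeomorphism $\phi$ of $S$ that is the identity near $\infty$. Write $S=\mathbb H^2/F$ for a complete hyperbolic metric of finite area, and orient the circle $S^1=\partial\mathbb H^2$.

Let $\mathcal A\subset S^1$ be the set of parabolic points over $\infty$, and $\mathcal M$ the set of those over the $n$ punctures. Put $\mathcal X=\mathcal A\sqcup\mathcal M$. For $z\in\mathcal M$, let $\mu_z$ be the positive generator of its stabilizer in $F$. Every meridian of $G$ is the image of some $\mu_z^{\pm1}$.

The complement of $L$ and the braid axis is the mapping torus of $\phi$. Its fundamental group $\Pi=F\rtimes\mathbb Z$ consists of the pairs $(\psi,i)$ with $\psi$ a lift of $\phi^i$ to $\mathbb H^2$. It acts on $S^1$ preserving the orientation, $\mathcal A$ and $\mathcal M$.

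For $a\in\mathcal A$, let $t_a\in\Pi$ be the lift of $\phi$ that is the identity on a small horoball at $a$. These elements are meridians of the axis, and $gt_ag^{-1}=t_{ga}$. Thus
$$G=\Pi/N,\qquad N=\langle t_a: a\in\mathcal A\rangle .$$
Identify $S^1\setminus\{a\}$ with $\mathbb R$ so that the stabilizer of $a$ in $F$ is the group of integer translations. Then $t_a$ has translation number $\pm\omega$. This is one of the standard definitions of $\omega$ ([Ma]; see also [FH1, §2]).

**Definition.** A *ray system* is a nonempty $\Pi$-invariant set of pairwise disjoint complete geodesics of $\mathbb H^2$, called *rays*, such that each ray has exactly one endpoint in $\mathcal A$, and the number $q$ of $F$-orbits of rays is finite. Here $\Pi$ acts on geodesics through their endpoints. The *degree* of the system is $d=q|\omega|$.

Ray systems are constructed in Section 6. Until then we fix one.

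List the other endpoints of the rays at $a$ in increasing order in $S^1\setminus\{a\}$, as $r_{a,j}$ with $j\in\mathbb Z$. The *sector* $(a,j)$, *based at* $a$, is the half-open arc $[r_{a,j},r_{a,j+1})$. For $x\in\mathcal X\setminus\{a\}$, put $\pi_a(x)=j$ if $x$ lies in this sector.

The group $\Pi$ permutes the sectors and preserves the differences $\pi_a(x)-\pi_a(y)$. The element $t_a$ shifts the indices at $a$ by $\pm d$, so $d$ is an integer. After replacing every $t_a$ by its inverse if necessary,
$$\pi_a(t_ax)=\pi_a(x)+d. \tag{1}$$

For $Y\subset\mathcal X$, write $\pi_a(Y)=\{\pi_a(y):y\in Y\setminus\{a\}\}$. A *gap* of a set $T\subset\mathbb Z$ is an integer outside $T$ that lies between two elements of $T$. Let $\gamma(T)$ be the number of gaps of $T$. A *gap of $Y$* is a sector $(a,j)$ such that $j$ is a gap of $\pi_a(Y)$.

**Lemma 2.1.** *Let $a\ne c$ be in $\mathcal A$ and let $x\in\mathcal X\setminus\{a\}$. If $\pi_a(x)\ne\pi_a(c)$, then $x\neq c$ and $\pi_c(x)=\pi_c(a)$.*

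*Proof.* The point $c$ is interior to a sector $[r_{a,j},r_{a,j+1})$. The complementary half-open arc $J=[r_{a,j+1},r_{a,j})$ contains $a$ and $x$. A ray at $c$ cannot end at $a$ or cross a ray at $a$, so it cannot end in the interior of $J$. Hence $J$ lies in a single sector based at $c$. ∎

**Lemma 2.2.** *A two-point set $\{x,y\}\subset\mathcal X$ has finitely many gaps.*

*Proof.* Choose an $F$-invariant family of horoballs $B_c$, $c\in\mathcal A$, so large that $B_c$ meets the geodesic from $r_{c,j}$ to $r_{c,j+1}$ for every $j$. If $\{x,y\}$ has a gap based at $c$, the geodesic $xy$ meets $B_c$.

The family is locally finite. Small enough horoballs at $x$ and $y$ miss every $B_c$ with $c\ne x,y$. So the geodesic $xy$ meets only finitely many $B_c$, and each $c$ contributes finitely many gaps. ∎

A *chain* is a sequence $c_0,\dots,c_{r+1}$ in $\mathcal X$, with consecutive terms distinct, such that $c_i\in\mathcal A$ and $\pi_{c_i}(c_{i-1})\ne\pi_{c_i}(c_{i+1})$ for $1\le i\le r$.

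**Lemma 2.3.** *In a chain, if $c_i\in\mathcal A$ and $l>i$, then $c_l\ne c_i$ and $\pi_{c_i}(c_l)=\pi_{c_i}(c_{i+1})$. The symmetric statement holds for $l<i$.*

*Proof.* Induct on $l-i$. If $l\ge i+2$, then $\pi_{c_{i+1}}(c_l)=\pi_{c_{i+1}}(c_{i+2})\ne\pi_{c_{i+1}}(c_i)$, and Lemma 2.1 applies. ∎

**Lemma 2.4.** *Let $Y\subset\mathcal X$ and $a\in\mathcal A$.*

1. *If $|\pi_a(Y)|\ge2$, then $\pi_c(a)\in\pi_c(Y)$ for all $c\in\mathcal A\setminus\{a\}$. In particular, $a$ lies in no gap of $Y$.*
2. *In all cases, $a$ lies in at most one gap of $Y$.*

*Proof.* (1) Choose $y\in Y$ with $\pi_a(y)\ne\pi_a(c)$ and apply Lemma 2.1.

(2) Suppose that $a$ lies in gaps based at $c\ne c'$. By (1), $\pi_c(c')\in\pi_c(Y)$ and $\pi_{c'}(c)\in\pi_{c'}(Y)$. The first inclusion gives $\pi_c(a)\neq\pi_c(c')$. By Lemma 2.1, $\pi_{c'}(a)=\pi_{c'}(c)\in\pi_{c'}(Y)$, a contradiction. ∎

## 3. Relations wind around the axis

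Put $[u,v]_c=\pi_c(v)-\pi_c(u)$ if $c\notin\{u,v\}$, and $[u,v]_c=0$ otherwise.

**Proposition 3.1.** *Suppose $d\ge3$. For every $x\in\mathcal M$ and $g\in N\setminus\{1\}$, there is $c\in\mathcal A$ such that $[x,gx]_c$ is a nonzero multiple of $d$.*

*Proof.* Let $e(u,v)=\sum_c\max\{|[u,v]_c|-1,\,0\}$ be the number of gaps of $\{u,v\}$. We use the following observation.

> (∗) If $[u,v]_a\ne0$ and $c\ne a$, then one of $[u,a]_c$ and $[a,v]_c$ is zero, and the other equals $[u,v]_c$.

Indeed, $\pi_a(c)$ differs from $\pi_a(u)$ or from $\pi_a(v)$, and Lemma 2.1 applies.

Let $W=\mathbb Z\cap(-d/2,d/2]$, which contains $-1$, $0$ and $1$. For $w\in\mathcal A$, let $f(w)$ be the number of $c$ with $[x,w]_c\notin W$. It is finite by Lemma 2.2. Call $w$ *normal* if $f(w)=0$. Let $N_0$ be generated by the $t_w$ with $w$ normal.

*Step 1: $N_0=N$.* We show that $t_w\in N_0$ by lexicographic induction on $(e(x,w),f(w))$. Suppose that $w$ is not normal, and choose $a$ with $p=[x,w]_a\notin W$. By (∗),
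$$e(x,w)=e(x,a)+e(a,w)+|p|-1 .$$
Since $|p|\ge2$, induction gives $t_a\in N_0$.

Choose $w'=t_a^iw$ with $p'=p+id\in W$. It suffices to show that $w'$ has smaller complexity than $w$. Note that $t_a^i$ carries the pair $(a,w)$ to $(a,w')$.

If $p'\ne0$, then (∗) and $|p'|\le|p|$ give $e(x,w')\le e(x,w)$ and $f(w')=f(w)-1$.

If $p'=0$, then $|p|\ge3$. Each gap of $\{x,w'\}$ is a gap of $\{x,a\}$, or is a gap of $\{a,w'\}$, or contains $a$. By Lemma 2.4(2),
$$e(x,w')\le e(x,a)+e(a,w)+1<e(x,w).$$

*Step 2.* Write $g=t_{a_1}^{i_1}\cdots t_{a_r}^{i_r}$, where $r\ge1$, the $a_l$ are normal, consecutive $a_l$ are distinct, and all $i_l\ne0$. Put $a_0=a_{r+1}=x$ and $p_l=[a_{l-1},a_{l+1}]_{a_l}$.

Each $p_l$ is a difference of two elements of $W$, so $|p_l|<d$. Moreover some $p_l$ is zero. Otherwise $a_0,\dots,a_{r+1}$ would be a chain, and Lemma 2.3 would give $\pi_{a_1}(a_{r+1})\neq\pi_{a_1}(a_0)$.

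Put $g_l=t_{a_1}^{i_1}\cdots t_{a_l}^{i_l}$, $c_0=x$, and $c_l=g_{l-1}a_l$ for $1\le l\le r+1$. Then $c_{r+1}=gx$, and
$$g_{l-1}^{-1}(c_{l-1},c_l,c_{l+1})=(a_{l-1},\,a_l,\,t_{a_l}^{i_l}a_{l+1}).$$
By (1), $[c_{l-1},c_{l+1}]_{c_l}=p_l+i_ld\ne0$. So the $c_l$ form a chain, and Lemma 2.3 gives $[x,gx]_{c_l}=p_l+i_ld$. Take $l$ with $p_l=0$. ∎

**Corollary 3.2.** *If there is a ray system with $d\ge3$, then $G$ is not free.*

*Proof.* The stabilizer of $x\in\mathcal M$ in $\Pi$ is a peripheral subgroup $\mathbb Z^2$. By Proposition 3.1 it meets $N$ trivially, so it embeds in $G$. ∎

## 4. Subgroups generated by meridians

Call $H\le F$ *$k$-meridional* if $H\ne F$ and $H=\langle\mu_{z_1},\dots,\mu_{z_k}\rangle$ for some $z_i\in\mathcal M$, not necessarily distinct. For such $H$, put $S_H=\mathbb H^2/H$. Let $\Lambda$ be the limit set of $H$, let $\Omega=S^1\setminus\Lambda$, and let $M_H$ be the set of parabolic points of $H$. The next lemma is a standard covering argument; compare [BDJW].

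**Lemma 4.1.** *Let $H=\langle\mu_{z_1},\dots,\mu_{z_k}\rangle$ be $k$-meridional.*

1. *$M_H=\bigcup_iHz_i$, and $(\mathbb H^2\cup\Omega)/H$ is a closed disc $\overline P$ minus at most $k$ interior marked points. The covering $S_H\to S$ extends to a local homeomorphism from the interior $P$ of $\overline P$ to $\mathbb R^2$.*
2. *If $f\in F\setminus\{1\}$ fixes a point of $\Lambda$, then a nonzero power of $f$ lies in $H$. In particular, $\mathcal A\subset\Omega$ and $H$ acts freely on $\mathcal A$.*

*Proof.* (1) The cusps of $S_H$ given by the $z_i$ cover cusps of $S$ with degree one. Filling them in gives a surface $P$ and a local homeomorphism $P\to\mathbb R^2$. Thus $P$ is not compact. It is simply connected because the $\mu_{z_i}$ generate $H$. So $P$ is a plane, and $S_H$ has exactly one further end.

Suppose that this end is a cusp. Then $S_H\to S$ is a finite cover and the cusp lies over $\infty$. The map $P\to\mathbb R^2$ is then proper, hence a homeomorphism, and $H=F$. This is excluded, so the end is a funnel, and (1) follows.

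(2) Each point of $\Lambda$ is parabolic or conical for $H$ [BM]. In the parabolic case, use the fact that point stabilizers in $F$ are cyclic. In the conical case $f$ is hyperbolic, and the projection of its axis returns to a compact subset of $S_H$ at arbitrarily large times. This projection covers a closed geodesic of $S$, so it is closed. ∎

Define $\kappa(H)$ to be **the number of $H$-orbits of gaps of $M_H$**.

This number is finite. The graph with vertex set $M_H$ and edges $h\{z_i,z_j\}$, $h\in H$, is connected, because the generators $\mu_{z_i}$ fix the $z_i$. So every gap of $M_H$ is a gap of some edge, and Lemma 2.2 applies.

Call a ray at $a$ *trapped* if its other endpoint lies in $\Lambda$. Let $\tau(H,a)$ be the number of trapped rays at $a$. It is finite because $a\in\Omega$.

**Lemma 4.2.** *Let $H$ be $k$-meridional and let $a\in\mathcal A$. There are nonempty sets $Y_1,\dots,Y_s\subset M_H$ with $\sum|Y_i|\le k$, and pairwise disjoint intervals $I_1,\dots,I_s\subset\mathbb Z$, such that the groups $H_i=\langle\mu_y:y\in Y_i\rangle$ and the sets $X_i=H_i\cdot(Y_i\cup\{a\})$ satisfy*
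$$H=H_1*\cdots*H_s,\qquad \pi_a(X_i)\subset I_i,\qquad \sum_i(|I_i|-1)\le\tau(H,a).$$

*Proof.* Let $\bar a\in\partial\overline P$ be the image of $a$. Since $H$ acts freely on $\mathcal A$, the rays at $a$ project to disjoint embedded geodesics in $S_H$. Each untrapped ray gives a chord of $\overline P$ from $\bar a$ to a different boundary point.

Choose $j_-<j_+$ with $\Lambda\subset(r_{a,j_-},r_{a,j_+})$. Cut $P$ along the chords given by the untrapped rays with indices in $[j_-,j_+]$. This produces one open disc $Q$ for each of the angles formed at $\bar a$.

Let $\widetilde Q\subset\mathbb H^2$ be the component adjacent to $a$ of the preimage of $Q\cap S_H$. For the two outermost discs, the closure of $\widetilde Q$ misses $\Lambda$, so these discs contain no marked points. For each other disc, $\widetilde Q$ lies between two consecutive untrapped rays at $a$.

Let $Q_1,\dots,Q_s$ be the discs that contain marked points. Join $\bar a$ to the marked points by arcs in these discs, disjoint except at $\bar a$. Lift the arcs starting at $a$, and let $Y_i$ be the set of endpoints of the lifts of the arcs in $Q_i$. The arcs determine a free basis of the fundamental group of the punctured disc. Hence $H=H_1*\cdots*H_s$.

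The group $H_i$ preserves $\widetilde Q_i$, so $X_i$ lies in the closure of $\widetilde Q_i$. Let $j<j'$ be the consecutive untrapped indices that bound $\widetilde Q_i$. Then $X_i\setminus\{a\}\subset[r_{a,j},r_{a,j'}]$. Also $r_{a,j'}\notin X_i$, because $X_i\subset\Lambda\cup\mathcal A$. Take $I_i=\{j,\dots,j'-1\}$. The $|I_i|-1$ rays with indices strictly between $j$ and $j'$ are trapped, which gives the last inequality. ∎

## 5. Pushing across the axis

Call the ray system *$k$-good* if $k\geq 3$ and
$$k+\tau(H,a)\le d\quad\text{for every $k$-meridional $H$ and every $a\in\mathcal A$.} \tag{2}$$

**Proposition 5.1.** *Suppose that the ray system is $k$-good. Let $H$ be $k$-meridional, and suppose that $\pi_a(M_H)$ has diameter at least $d$ for some $a\in\mathcal A$. Then there is an epimorphism $\rho:H\to H'\le F$ such that:*

- *$\rho$ sends meridians to meridians and commutes with the projections to $G$;*
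- *either $H'=F$ or $\kappa(H')<\kappa(H)$.*

*Proof.* Apply Lemma 4.2 at $a$, and write $\tau=\tau(H,a)$. Put $X=M_H\cup Ha$. By Lemma 2.4(1), $\pi_c(X)=\pi_c(M_H)$ for all $c\in\mathcal A$. So $X$ and $M_H$ have the same gaps.

**Step 1. The pieces of $X$.** Let $\mathcal B$ be the bipartite graph whose vertices are the points $ha$ and the cosets $hH_i$, with $ha$ joined to each $hH_i$. Since $H$ acts freely on $Ha$, this is the Bass–Serre tree of the free product.

For $C=hH_i$, put $X_C=hX_i$. These sets cover $X$, by Lemma 4.1(1). The set $X_C\cap\mathcal A$ consists of the neighbours of $C$ in $\mathcal B$. If $C\ne C'$ are neighbours of $v\in Ha$, then $\pi_v(X_C)$ and $\pi_v(X_{C'})$ are disjoint.

*(a) If the path in $\mathcal B$ from $v\in Ha$ to $C'$ starts with the edge $vC$, then $\pi_v(X_{C'})\subset\pi_v(X_C)$.*

Let $v=v_0,\dots,v_r$ be the points of $Ha$ on this path. For $x\in X_{C'}\setminus\{v_r\}$, the sequence $v_0,\dots,v_r,x$ is a chain. So (a) follows from Lemma 2.3.

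*(b) If $c\in\mathcal A\setminus X_C$ and $|\pi_c(X_C)|\ge2$, then $c\notin X$, $\pi_c(X)=\pi_c(X_C)$, and $\pi_c$ is constant on $X_{C'}$ for every $C'\ne C$.*

Let $v$ be the neighbour of $C$ in the direction of $C'$. By Lemma 2.4(1), $\pi_v(c)\in\pi_v(X_C)$. For $x\in X_{C'}\setminus\{v\}$, statement (a) gives $\pi_v(x)\notin\pi_v(X_C)$. By Lemma 2.1, $x\ne c$ and $\pi_c(x)=\pi_c(v)$. This proves (b).

Put $T_i=\pi_a(X_i)\subset I_i$ and $T=\pi_a(X)$. By (a), $T=\bigcup T_i$.

**Step 2. Packing the intervals.** We claim that there are integers $e_i$ such that $T'=\bigcup_i(T_i+e_id)$ satisfies
$$\gamma(T')\le\gamma(T)-1, \tag{3}$$
$$\gamma(T')\le\gamma(T)-2\quad\text{if the intervals $I_i+e_id$ have a common point.} \tag{4}$$

By (2), $\sum|I_i|\le s+\tau\le d$. Let $u$ be the number of residue classes mod $d$ that meet $T$. Then $|T'|\ge u$ for every choice of the $e_i$. The interval spanned by $T$ contains at least $d+1$ integers, so $\gamma(T)\ge d-u$.

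Suppose that $\bigcup I_i$ misses a residue class. Translate each $I_i$ by a multiple of $d$ so that all of them lie between two consecutive members of that class. Then $\gamma(T')\le d-1-u$, which gives (3).

Otherwise the $I_i$ project to a partition of $\mathbb Z/d$ into arcs, and they can be translated by multiples of $d$ into one interval of $d$ integers. Then $\gamma(T')\le d-u$. In this case $|T|=u$, so $\gamma(T)\ge d+1-u$. Again (3) holds.

If the translated intervals have a common point, their union is an interval of at most $1+\tau\le d-k+1\le d-2$ integers. Then $\gamma(T')\le d-2-u$, which gives (4).

**Step 3. The push.** Put $w_i=t_a^{e_i}\in N$. Define $\rho:H\to F$ to be conjugation by $w_i$ on the free factor $H_i$, and let $H'=\rho(H)$. The first assertion of the proposition is then clear.

Assume that $H'\ne F$, so that $H'$ is $k$-meridional. For $C=hH_i$, put
$$g_C=\rho(h)\,w_i\,h^{-1}\in\Pi,\qquad X'_C=g_CX_C=\rho(h)w_iX_i .$$
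The element $g_C$ depends only on the coset $C$. It sends $ha$ to $\rho(h)a$, and $g_{h'C}=\rho(h')g_Ch'^{-1}$ for $h'\in H$. By Lemma 4.1(1), the union of the sets $X'_C$ is $X'=M_{H'}\cup H'a$.

**Step 4. Counting the gaps of $X'$.** We show that the number of $H'$-orbits of gaps of $X'$ is at most
$$\kappa(H)-\gamma(T)+\gamma(T'). \tag{5}$$

Let $(c',j')$ be a gap of $X'$. Call a coset $C$ *left* if $\pi_{c'}(X'_C)$ has an element less than $j'$, and *right* if it has an element greater than $j'$. Each $X'_C$ meets $\mathcal M$, so every $C$ is left or right, possibly both. Both kinds occur.

*Case 1: some $C$ is both left and right, and $c'\notin X'_C$.* Then $g_C^{-1}(c',j')$ is a gap of $X_C$ based at a point $c\notin X_C$. By (b), it is a gap of $X$, the point $c$ is not in $Ha$, and $C$ is the only coset with $|\pi_c(X_C)|\geq 2$.

Thus the gaps in Case 1 lie in the image of a well-defined $\rho$-equivariant map $\sigma\mapsto g_C\sigma$. Its domain is an $H$-invariant set of gaps of $X$ based outside $Ha$. The gaps of $X$ based in $Ha$ form exactly $\gamma(T)$ orbits, since $H$ acts freely on $Ha$. So Case 1 accounts for at most $\kappa(H)-\gamma(T)$ orbits.

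*Case 2: all other gaps.* We find a vertex $ha$ with $\rho(h)a=c'$ that has a left neighbour and a right neighbour, possibly equal.

If some $C$ is both left and right, then $c'\in X'_C$, and a neighbour of $C$ is such a vertex. If no $C$ is both, then connectedness of $\mathcal B$ gives a vertex $ha$ with a left neighbour $C$ and a right neighbour $C'$. The point $\rho(h)a$ belongs to both $X'_C$ and $X'_{C'}$, so it must equal $c'$.

After translating the gap by $\rho(h)^{-1}$, we may assume that $h=1$ and $c'=a$. The set $\bigcup_i\pi_a(w_iX_i)$ equals $T'$, by (1). It has elements on both sides of $j'$, and it does not contain $j'$. So $j'$ is a gap of $T'$. Case 2 therefore accounts for at most $\gamma(T')$ orbits. This proves the bound (5).

**Step 5. Conclusion.** A gap of $M_{H'}$ is a gap of $X'$ unless it contains a point of $H'a$.

If $|\pi_a(M_{H'})|\ge2$, there are no such exceptions, by Lemma 2.4(1). Then (3) and (5) give $\kappa(H')<\kappa(H)$.

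Otherwise $\pi_a(M_{H'})$ is a single integer. It lies in every $I_i+e_id$, since $w_iY_i\subset M_{H'}$. So (4) holds. By Lemma 2.4(2), the exceptions form at most one orbit. Hence $\kappa(H')\le\kappa(H)-2+1$. ∎

**Theorem 5.2.** *If there is a $k$-good ray system, then the conclusion of Theorem B holds for $k$, and $G$ is not free.*

*Proof.* Lift the given $k$ meridians to meridians of $F$, and let $H$ be the subgroup they generate. Apply Proposition 5.1 repeatedly, each time replacing the lifts by their images under $\rho$. This does not change their images in $G$.

Since $\kappa$ is a nonnegative integer, the process stops. At that point either $H=F$, or $\pi_a(M_H)$ has diameter less than $d$ for every $a$.

In the second case, take $x\in M_H$ and $g\in H\cap N$. Then $gx\in M_H$. Since $d\ge k\ge3$, Proposition 3.1 forces $g=1$. So $H$ injects into $G$. The last assertion is Corollary 3.2. ∎

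## 6. Construction of good ray systems

We use the Nielsen–Thurston classification in its geodesic form [CB]. Cut $S$ along the geodesic canonical reducing curves of $\phi$, and let $\Sigma$ be the piece containing the cusp $\infty$. The mapping class induced on $\Sigma$ is pseudo-Anosov or periodic.

The complement of $\Sigma$ in the plane consists of $m\ge2$ *holes*. Each hole is either a puncture or a disc containing at least two punctures.

**Proposition 6.1.** *Suppose that $\phi|_\Sigma$ is pseudo-Anosov with $q$ prongs at $\infty$. Then there is a ray system that is $k$-good whenever $3\le k\le q|\omega|$.*

*Proof.* Let $\lambda\subset\Sigma$ be the stable geodesic lamination. It is compact, and its complementary region at $\infty$ is a once-punctured ideal $q$-gon. Join the cusp to the $q$ ideal vertices by geodesics. The lifts of these geodesics form a ray system of degree $q|\omega|$. We show that no ray is trapped for any $k$-meridional $H$.

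Suppose otherwise. Then a lifted leaf of $\lambda$ has an endpoint in $\Lambda$. In $S_H$, the corresponding half-leaf stays within bounded distance of the convex core and avoids small cusp neighbourhoods. It therefore stays in a compact set. Its accumulation set $\lambda'$ is a nonempty compact union of leaves of the preimage of $\lambda$.

Let $K$ be the closed $1$-neighbourhood of $\lambda'$. Finitely generated subgroups of free groups are separable. By Scott's criterion [Sc], there is a finite cover $S'\to S$ and a covering $S_H\to S'$ over $S$ that embeds $K$. The image of $K$ is the closed $1$-neighbourhood of the image $\lambda''$ of $\lambda'$.

In each component of the preimage of $\Sigma$ in $S'$, the preimage of $\lambda$ is the stable lamination of a pseudo-Anosov map, namely a lift of a power of $\phi|_\Sigma$. It is therefore minimal. Hence $\lambda''$ contains the whole preimage of $\lambda$ in one such component.

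In particular, $\lambda''$ contains the sides of a punctured ideal polygon around a cusp over $\infty$. Following these sides and cutting across the spikes gives a loop around that cusp in the image of $K$. This loop lifts to a loop in $S_H$. So a nontrivial element of $H$ fixes a point of $\mathcal A$, contrary to Lemma 4.1(2). ∎

**Proposition 6.2.** *Suppose that $\phi|_\Sigma$ is periodic and $3\le k<|\omega|+1$. Then there is a $k$-good ray system.*

*Proof.* Collapse each hole to a point. Up to isotopy and conjugacy, $\phi$ becomes a rotation of the plane, of order $\nu\ge1$. If $\nu=1$, choose the centre away from the holes. Let $q_0$ be the number of holes other than the centre. Then $q_0\ge2$, and $\nu$ divides $q_0$.

Choose an invariant family of disjoint arcs, one from $\infty$ to each non-central hole. Such a family is obtained by lifting arcs from the quotient by the rotation. In the single case where $q_0=\nu=2$ and the centre is a hole, add two further disjoint arcs from $\infty$ to the centre, interchanged by the rotation. The arcs are pairwise non-isotopic. Let $q$ be their number.

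A lift of an arc to $\mathbb H^2$ runs from a point $a\in\mathcal A$ either to a point of $\mathcal M$ or to a lift of the oriented boundary of a hole. Replace it by the geodesic from $a$ to that point, or to the forward endpoint of that lift. These geodesics do not cross, since the arcs are disjoint. They form a ray system with $q$ orbits.

*Counting trapped rays.* Let $H$ be $k$-meridional, and consider a trapped ray at $a$. We claim that the corresponding lifted arc in $P$ ends on a homeomorphic lift of a hole $D$.

If $D$ is a puncture, this follows from Lemma 4.1. If $D$ is a disc, Lemma 4.1(2) shows that the arc ends on a closed lift of $\partial D$. This curve bounds a compact disc $E\subset P$. The map $P\to\mathbb R^2$ is open, so the frontier of the image of $E$ lies in $\partial D$. Hence $E$ maps onto $D$, with interior going to interior. This map is a covering, and so is a homeomorphism. The claim follows.

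Distinct homeomorphic lifts of holes are disjoint, and $P$ has at most $k$ marked points. If the hole $D$ contains $n_D$ punctures and receives $q_D$ arcs, we obtain
$$\tau(H,a)\le k\cdot\max_D\frac{q_D}{n_D}.$$

The integer $d=q|\omega|$ exceeds $q(k-1)$. The possibilities are as follows.

| Case | $q$ | $\tau(H,a)\le$ | $d\ge$ |
|---|---|---|---|
| $q_0\ge3$ | $q_0$ | $k$ | $3k-2$ |
| $q_0=2$, $\nu=1$ | $2$ | $k$ | $2k$ |
| $q_0=\nu=2$, centre not a hole | $2$ | $k/2$ | $2k-1$ |
| $q_0=\nu=2$, centre a hole | $4$ | $2k$ | $4k-3$ |

In the second row $\phi$ fixes each arc, so $d$ is even. In the third row the two holes are interchanged, so each contains $n/2\ge2$ punctures. Since $k\ge3$, inequality (2) holds in every row. ∎

## 7. Proofs of the main results

**Proof of Theorem B and its version in Theorem C.** In the periodic case, apply Proposition 6.2. In the pseudo-Anosov case, $q|\omega|$ is an integer and $q|\omega|\geq|\omega|$. So either hypothesis on $k$ gives $k\le q|\omega|$, and Proposition 6.1 applies. In both cases Theorem 5.2 gives the result. It also shows that $G$ is not free. ∎

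It remains to treat links of meridional rank at most two. Here classical results suffice.

**Lemma 7.1.** *Let $n\ge3$. Suppose that $|\omega|>1$, or that $\phi|_\Sigma$ is pseudo-Anosov and $q|\omega|>1$. Then $\operatorname{mr}(L)\ge3$.*

*Proof.* We use three known facts.

- A link whose group is generated by two meridians has bridge number at most two [BZim, Corollary 3.3].
- If a link has bridge number at most two, its double branched cover has cyclic fundamental group. Also, every incompressible torus in its exterior is boundary-parallel. The second statement follows from [Me], since nontrivial two-bridge links are prime and alternating.
- Fill all cusps of a pseudo-Anosov mapping torus along slopes that meet the degeneracy loci at least twice. Then the suspended stable lamination is essential in the filled manifold, whose universal cover is $\mathbb R^3$ [GO, §§5–6].

Collapsing the holes gives a braid $\beta_0\in B_m$ with $\omega(\beta_0)=\omega$. Let $L_0$ be its closure. We claim that $L_0$ is non-split, is neither the unknot nor the Hopf link, and has bridge number at least three if $m\ge3$.

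Suppose that $\beta_0$ is periodic. Then $L_0$ is either a torus link $T(m,p)$ with $|p|>m$, or the union of $T(m-1,p)$ with the core of the solid torus, where $|p|>m-1\ge2$. These links are non-split and have bridge number $m$, and none is a Hopf link.

Suppose that $\beta_0$ is pseudo-Anosov. The double branched cover of $L_0$ is a filling of a double cover of the mapping torus of $\beta_0$. Over $L_0$, each filling curve doubly covers a meridian, so it meets the degeneracy locus at least twice. Over the axis, each filling curve is a lift of the meridian of the axis, so it meets the locus $q|\omega|\ge2$ times. The double branched cover is therefore covered by $\mathbb R^3$. It is irreducible and its fundamental group is not cyclic. This proves the claim.

If all holes are punctures, then $L=L_0$ and $m=n\ge3$, so $\operatorname{bridge}(L)\ge3$.

Otherwise, $L$ is obtained from $L_0$ by replacing components with closed braids in their tubular neighbourhoods, at least one of which has two or more strands. The boundary torus of that neighbourhood is incompressible in the exterior of $L$. Both of its sides have nonabelian fundamental group, so it is not boundary-parallel. Again $\operatorname{bridge}(L)\ge3$.

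In both cases the first fact gives $\operatorname{mr}(L)\ge3$. ∎

**Proof of Theorem A and its version in Theorem C.** Put $k=\operatorname{mr}(L)$. Since $L$ is not the unknot, $k\ge2$. Suppose that $k<n$ and $k<|\omega|+1$, or, for Theorem C, that $k<n$ and $k<q|\omega|+1$. Then $n\ge3$, and Lemma 7.1 gives $k\ge3$.

By Theorem B, or its version in Theorem C, the group $G$ is free. But we showed in that proof that $G$ is not free. ∎

**Proof of Corollary 1.** Since $|\omega|>n-2\ge1$, Lemma 7.1 shows that $L$ is not the unknot. Theorem A gives $\operatorname{mr}(L)>n-1$. ∎

**Proof of Corollary 2.** There are $u,v\ge1$ such that the walk reaches $1$ in $u$ steps, and $\Delta^2$ in $v$ steps, with positive probability. So a block of $uv$ steps has each of the products $1$ and $\Delta^{2u}$ with positive probability. Call a block with one of these two products *central*.

Divide the $\ell$ steps into blocks of length $uv$ and a remainder. Condition on which blocks are central and on all steps outside the central blocks. Since $\Delta^2$ is central in $B_n$, the value of $\omega$ is then a constant plus $u$ times a binomial variable. This variable has a fixed parameter in $(0,1)$ and $R$ trials, where $R$ is the number of central blocks.

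The conditional probability that $|\omega|\le n-2$ is therefore $O(R^{-1/2})$. Outside an event of exponentially small probability, $R$ is at least a fixed positive multiple of $\ell$. Corollary 1 completes the proof. ∎
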